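\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\Proof}{\medskip\noindent{\it Proof --- }}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\bP}{\mathbb P}
\newcommand{\sz}{\mathsf z}
\newcommand{\la}{\lambda}
\newcommand{\vt}{\vartheta}
\newcommand{\ve}{\varepsilon}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Res}{\operatorname{Res}}

\title{The threshold singularity\\
of the dynamic structure factor of the Bose gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the behaviour of the zero-temperature dynamic structure factor of the
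Lieb--Liniger gas at its lower threshold, at fixed momentum and in the thermodynamic
limit. For every repulsive coupling, and every momentum in $(0,2k_F)$ outside a finite
set, the spectral weight within distance $t$ of the threshold is $(A+o(1))t^{\beta}$.
The exponent is the one predicted by Imambekov and Glazman. The amplitude is explicit
and its zeros, if any, are isolated. The proof splits each form factor into a sine
determinant and a regular symmetric function, and makes no assumption on the
convergence of form factor series.
\end{abstract}

\tableofcontents

\section{Introduction}

The dynamic structure factor
\begin{equation}\label{dsf}
 S(k,\omega)=\frac1L\sum_n|\langle n|\rho_k|\Omega\rangle|^2\,\delta(\omega-E_n+E_0)
\end{equation}
gives the rate at which the ground state $\Omega$ of a gas absorbs momentum $k$ and
energy $\omega$ from a probe coupled to its density. For one-dimensional bosons with
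contact repulsion \cite{LL} it has been computed numerically \cite{CC} and measured
by Bragg spectroscopy \cite{Mei}. Its support is bounded from below by the hole branch
$\omega_*(k)$ found by Lieb in 1963 \cite{Lieb}. The behaviour of $S$ at this edge lies
beyond Luttinger liquid theory, because it involves a hole deep in the Fermi sea.

In 2006, Pustilnik, Khodas, Kamenev and Glazman \cite{PKKG} related such edges to the
X-ray edge problem for a mobile impurity. Two years later, Imambekov and Glazman
\cite{IG} (see also \cite{CP}) predicted that in the Bose gas
\begin{equation}\label{prediction}
 S(k,\omega)\propto\big(\omega-\omega_*(k)\big)^{\beta(k)-1},
 \qquad\omega\downarrow\omega_*(k),
\end{equation}
and expressed $\beta(k)$ through the shift function of the Bethe ansatz. This is a
central prediction of nonlinear Luttinger liquid theory \cite{ISG}. The prefactor was
related to form factors in \cite{SPCI}. In 2012, Kitanine, Kozlowski, Maillet, Slavnov
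and Terras \cite{KKMST12} derived exponent and prefactor from the form factor series,
by keeping the states expected to dominate and replacing their form factors by limiting
values. Kozlowski \cite{Koz21} later analysed the XXZ chain in detail, starting from a
series whose convergence is assumed. As far as we know, \eqref{prediction} has not been
proved for the Bose gas at any finite coupling.

The difficulty lies in the order of the limits. A form factor close to the threshold
contains a power $L^{-\beta}$, and this exponent depends on the state. Among the states
within distance $t$ of the threshold it varies by an amount of order $t$. The volume
must tend to infinity before $t$ tends to zero, so replacing the exponent by its
limiting value changes individual terms by unbounded factors.

\bigskip

In this article we prove \eqref{prediction} in integrated form. The argument has a parallel in
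the work of Kitanine, Kozlowski, Maillet, Slavnov and Terras on the generalised sine
kernel \cite{KKMST09}. They write an interacting quantity as a free-fermion expression
multiplied by a symmetric function. They then evaluate it as if that function were a
pure product, in which case one is left with a sine-type determinant whose power law is
fixed by the endpoint values of a function $\nu$. Their density theorem justifies this
reduction for a fixed number of integrations. In our problem the number of excitations
is unbounded. We rely on a statement on random Young diagrams,
which shows that the endpoint values of $\nu$ may be frozen in the sum, although they
may not be frozen in its terms.

Section~\ref{results} states the results and Section~\ref{series} recalls the form
factor series. The proof then has three steps:
\begin{itemize}
\item Section~\ref{states} identifies all eigenstates close to the threshold;
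\item Section~\ref{ff} estimates their form factors, uniformly up to a macroscopic
excitation level;
\item Section~\ref{sum} carries out the summation.
\end{itemize}
The appendices contain the facts on Young diagrams that we use, three lemmas, and the
freezing theorem.

\section{Statement of the problem and main results}\label{results}

\subsection{The Bose gas: assumptions and notations}

Fix a coupling $c>0$ and a density $D>0$, and put $L=N/D$, $k_F=\pi D$. The Hamiltonian
\[
 H=-\sum_{j=1}^N\partial_{x_j}^2+2c\sum_{j<l}\delta(x_j-x_l)
\]
acts on symmetric functions on $(\R/L\Z)^N$. Let $\Omega$ be its normalised ground
state and $E_0$ the ground state energy. For $k\in2\pi\Z/L$ let
$\rho_k=\sum_je^{ikx_j}$. We study the primitive of \eqref{dsf},
\[
 S_N(k,\omega)=L^{-1}\big\|\mathbf 1_{(-\infty,\omega]}(H-E_0)\,\rho_k\Omega\big\|^2 .
\]

Set $\theta(z)=2\arctan(z/c)$, $K=\theta'$ and
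$\cK f(z)=\frac1{2\pi}\int_{-q}^qK(z-w)f(w)\,dw$. The operator $\cK$ preserves
positivity and has sup-norm $\frac2\pi\arctan(q/c)<1$. The dressed charge and energy
solve
\[
 Z-\cK Z=1,\qquad \ve-\cK\ve=z^2-h_0,
\]
where $q$ and $h_0$ are fixed by $\int_{-q}^qZ=2\pi D$ and $\ve(\pm q)=0$. We write
\[
 p(z)=\int_0^zZ,\qquad v=\ve'/Z,\qquad v_F=v(q),\qquad \mathsf e=\ve\circ p^{-1}.
\]
The function $\mathsf e$ is even and strictly convex (Lemma~\ref{convex}), and
$\mathsf e(\pm k_F)=0$. For $0<k<2k_F$, the rapidity $\vt\in(-q,q)$ of the hole and its
energy are given by
\[
 p(\vt)=k_F-k,\qquad \omega_*(k)=-\mathsf e(k_F-k).
\]
The shift function $\nu$ and the exponents are defined by
\begin{equation}\label{nu}
 \nu-\cK\nu=\frac{\theta(z-\vt)-\theta(z-q)}{2\pi},\qquad
 \nu_+=1+\nu(q),\quad\nu_-=\nu(-q),\quad\beta=\nu_+^2+\nu_-^2 .
\end{equation}
The equations extend $Z,\ve,\nu$ analytically to $|\Im z|<c$. The driving term in
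\eqref{nu} is $\cK\mathbf 1_{[\vt,q]}$, so $0<\nu<Z-1$ on $[-q,q]$.

Let $\mathcal X$ be the set of $k\in(0,2k_F)$ for which one of $\nu(-q)$, $\nu(\vt)$,
$\nu(q)$ is an integer. These are non-constant analytic functions of $\vt\in[-q,q]$, so
$\mathcal X$ is finite. It is empty when $c\ge\pi D$, since then $q\le c$ and $Z\le2$.

The amplitude involves the following objects:
\begin{gather*}
 \eta_\vt(f)=f(q)-f(\vt)+\int_{-q}^qf'\nu,\qquad
 Q(z,w)=\log\Big[|z-w+ic|\,\frac{p(z)-p(w)}{z-w}\Big],\\
 R_\vt(z)=\frac{z-q}{z-\vt}\exp\Big\{-\int_{-q}^q\frac{\nu(w)\,dw}{z-w}\Big\},\qquad
 \Lambda(z)=\frac{R_\vt(z)}{iR_\vt(z+ic)} .
\end{gather*}
The boundary values of $\Lambda$ from above and below $(-q,q)$ satisfy
$\Lambda_-=e^{-2\pi i\nu}\Lambda_+$, and $\Lambda_+$ continues meromorphically across the
interval with a simple pole at $\vt$. For $f$ holomorphic near $[-q,q]$ put
\begin{equation}\label{sigma}
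 \sigma_\vt(f)=\frac1{2\pi i}\oint_{|z+q|=\varrho}\frac{\Lambda f\,dz}{1-e^{-2\pi i\nu}}
 -\frac1{2\pi i}\int_{-q+\varrho}^{q}\Lambda f\,dz
 +\frac{f(\vt)\Res_\vt\Lambda_+}{e^{2\pi i\nu(\vt)}-1}.
\end{equation}
The second integral runs just above the real axis. By the jump relation,
\eqref{sigma} does not depend on the small radius $\varrho$. Let
\begin{equation}\label{fred}
 \cD(\vt)=\sum_{n\ge0}\frac{(-1)^n}{n!}\,
 \sigma_\vt^{\otimes n}\Big(\det_{n}\big[K(z_a-z_b)-1\big]\Big)
\end{equation}
be the Fredholm determinant of the kernel $K-1$ relative to $\sigma_\vt$. Finally, with
$\varphi(s)=\nu\big(p^{-1}((2s-1)k_F)\big)$ and $s_*=1-k/2k_F$, set
\begin{multline*}
 \mathcal C=2\,\mathrm{p.v.}\!\int_0^1\frac{\varphi(s)\,ds}{s_*-s}
 -\frac12\int_0^1\!\!\int_0^1\Big(\frac{\varphi(s)-\varphi(s')}{s-s'}\Big)^2ds\,ds'\\
 -\int_0^1\Big[\frac{\varphi(s)^2-\nu_-^2}{s}
 +\frac{(1+\varphi(s))^2-\nu_+^2}{1-s}\Big]ds .
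\end{multline*}

\subsection{The main results}

\begin{theorem}\label{main}
Let $c,D>0$ and $k\in(0,2k_F)\setminus\mathcal X$, and let $k_N\in2\pi\Z/L$ tend to $k$.
If $\omega<\omega_*(k)$, then $S_N(k_N,\omega)=0$ for large $N$. Above the threshold,
\begin{equation}\label{asymp}
 \lim_{t\downarrow0}\ \limsup_{N\to\infty}\
 \Big|\,t^{-\beta}S_N\big(k_N,\omega_*(k)+t\big)-A(k)\Big|=0,
\end{equation}
where
\[
 A(k)=\frac{\cA(k)}{D\,\Gamma(1+\beta)\,
 [2k_F(v_F-v(\vt))]^{\nu_+^2}\,[2k_F(v_F+v(\vt))]^{\nu_-^2}}
\]
and, $G$ being the Barnes function,
\begin{equation}\label{ampl}
 \cA(k)=(2\pi)^{\nu(-q)-\nu(q)}
 \bigg[\frac{2k_F\sin\pi\nu(\vt)}{\pi k}\,
 \frac{G(1+\nu_+)G(1-\nu_-)\,\cD(\vt)}{\det(1-\cK)}\bigg]^2
 e^{\mathcal C-\eta_\vt\otimes\eta_\vt(Q)} .
\end{equation}
\end{theorem}

The next statement shows that $\beta$ is the true exponent.

\begin{prop}\label{nonzero}
The zeros of $\cA$ in $(0,2k_F)\setminus\mathcal X$, if any, are isolated. Moreover
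$\cA(k)\to D^2Z(q)^2$ as $k\to0$.
\end{prop}

In particular, for every coupling and all $k$ outside a countable set, each
thermodynamic limit point of $S_N(k_N,\omega_*(k)+t)$ is equivalent to $A(k)t^\beta$ as
$t\downarrow0$, with $A(k)>0$.

\subsection{Comparison with known results}

The exponent $\beta-1$ is the one obtained heuristically in \cite{IG,KKMST12}. By
\eqref{nu}, it increases strictly with $k$, from $0$ at $k=0$ to $2Z(q)(Z(q)-1)$ at
$k=2k_F$. Here $Z(q)^2$ is the Luttinger parameter. The amplitude has the same structure
as those of \cite{SPCI,KKMST12}; we have not compared the expressions term by term. As
$c\to\infty$ one finds $\beta\to1$ and $A\to1/4\pi k$, the values for free fermions.

The large volume behaviour of a form factor with a fixed number of particles and holes
is known \cite{Sl,KKMST11a,Koz11,SPCI}, and Section~\ref{ff} uses the separation into a
smooth and a discrete part found in those works. The exact sum of the limiting form
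factors is also known \cite{KKMST11b}. The new steps are the proof that no other states
contribute, the estimate of the form factors up to a level proportional to $L$, and the
summation with state-dependent exponents.

\section{The initial form factor series}\label{series}

\subsection{Notations}

We use the following results of \cite{LL,YY,Dor}. The operator $H$ has an orthonormal
eigenbasis labelled by the sequences $J=(J_1<\dots<J_N)$ in $\mathbb I=\Z+\frac{N+1}2$.
The Bethe roots $\la_1<\dots<\la_N$ are the unique real solution of
\[
 y(\la_b)=J_b,\qquad y(z)=\frac1{2\pi}\Big(Lz+\sum_a\theta(z-\la_a)\Big).
\]
The energy is $E=\sum\la_b^2$ and the momentum is $P=\sum\la_b=\frac{2\pi}L\sum J_b$.
The ground state has quantum numbers $I_a=a-\frac{N+1}2$. We denote its roots by
$\mu_a$ and its counting function by $y_0$.

Constants $C$ and symbols $O$ are independent of $N$ and of the state, and locally
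uniform in $c$. On the real axis $L/2\pi\le y'\le CL$ and $|y''|\le CL$. We set
\[
 \eta=\sum_b\delta_{\la_b}-\sum_a\delta_{\mu_a},\qquad
 F(z)=y(z)-y_0(z)=\frac{\eta(\theta(z-\cdot))}{2\pi},
\]
and $|J-J'|=\sum_b|J_b-J'_b|$. The Gaudin matrix of $x\in\R^N$ is
\[
 \mathcal G(x)_{ab}=\delta_{ab}\Big(L+\sum_lK(x_a-x_l)\Big)-K(x_a-x_b).
\]

\begin{lemma}\label{stab}
For any two states, $\sum_b|\la_b-\la_b'|\le2\pi|J-J'|/L$. Moreover,
\begin{equation}\label{ground}
 \mu_a=p^{-1}(2\pi I_a/L)+O(L^{-2}),\qquad y_0=Lp/2\pi+O(1/L).
\end{equation}
The last estimate holds, with any fixed number of derivatives, on $|\Im z|\le c/2$.
\end{lemma}

\Proof Let $B(x)_b=Lx_b+\sum_a\theta(x_b-x_a)$. Then
$B(x)-B(x')=\overline{\mathcal G}(x-x')$, where $\overline{\mathcal G}$ is the mean of
$\mathcal G$ over the segment from $x'$ to $x$. This matrix is symmetric and diagonally
dominant with margin $L$. Its inverse therefore has norm at most $1/L$ on $\ell^\infty$
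and on $\ell^1$. This gives the first claim.

Next, $p(z)=z+\frac1{2\pi}\int_{-q}^q\theta(z-w)Z(w)\,dw$. For
$x_a=p^{-1}(2\pi I_a/L)$ the midpoint rule gives
$Lz+\sum_a\theta(z-x_a)=Lp(z)+O(1/L)$, also after differentiation in $z$. Hence
$B(x)=2\pi I+O(1/L)$ in $\ell^\infty$, and \eqref{ground} follows. \qed

\subsection{The determinant representation}

Let $w(J)=|\langle J|\rho(0)|\Omega\rangle|^2$, where $\rho(0)=\sum_j\delta(x_j)$. Then
\begin{equation}\label{expansion}
 S_N(k,\omega)=L\sum_{J:\ P=k,\ E-E_0\le\omega}w(J).
\end{equation}
Define
\[
 R(z)=\prod_a\frac{z-\la_a}{z-\mu_a}=1+\sum_a\frac{r_a}{z-\mu_a},\qquad
 \mathsf C(x,x')=\det{}^2\Big[\frac1{x_a-x'_b}\Big],
\]
and $K_{ab}=K(\mu_a-\mu_b)$. Note that $\sum r_a=-P$. Since
$R(z-ic)=e^{2\pi iF(z)}R(z+ic)$,
\begin{equation}\label{da}
 d_a:=\sum_bK_{ab}r_b=iR(\mu_a+ic)\big(1-e^{2\pi iF(\mu_a)}\big).
\end{equation}
Slavnov's formula \cite{Sl} (see also \cite{CC}), combined with the norm formula of
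Gaudin and Korepin \cite{Kor}, states that for $P\ne0$
\begin{equation}\label{slavnov}
 w(J)=\frac{\mathsf C(\mu,\la)}{\det\mathcal G(\mu)\det\mathcal G(\la)}
 \prod_{a<b}\frac{(\mu_a-\mu_b)^2+c^2}{(\la_a-\la_b)^2+c^2}\
 \bigg(\frac P{d_1}\det\big[\delta_{ab}d_a-(K_{ab}-K_{1b})r_b\big]\bigg)^2 .
\end{equation}
The passage from the lattice regularisation to the continuum that underlies these
formulae is justified in \cite{Dor,Koz11}.

The matrix $\mathbb L=[\delta_{ab}d_a-K_{ab}r_b]$ annihilates the vector $\mathbf 1$. The
columns of its adjugate are thus multiples of $\mathbf 1$, and
$\det(\mathbb L+\mathbf 1u^T)$ is a fixed multiple of $\sum_bu_b$. Comparing
$u_b=K_{1b}r_b$ with $u_b=r_b$ shows that the last factor in \eqref{slavnov} equals
\begin{equation}\label{DN}
 \cD_N^2\prod_ad_a^2,\qquad
 \cD_N=\det\big[\delta_{ab}-(K_{ab}-1)\,r_b/d_b\big].
\end{equation}

At fixed quantum numbers the roots are analytic in $c$. If $J_b=I_a$, then
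$\la_b-\mu_a\sim2P/cL$ as $c\to\infty$. So for $P\neq0$ an equality $\la_b=\mu_a$ can
hold only at isolated values of $c$. Since $w(J)$ is continuous in $c$ and our
estimates are locally uniform in $c$, we may assume that no such equality occurs.

\section{The states close to the threshold}\label{states}

\subsection{Reduction to a free dispersion relation}

Put $\cE(J)=\sum_b\big[\mathsf e(2\pi J_b/L)-\mathsf e(2\pi I_b/L)\big]$.

\begin{lemma}\label{energy}
{\rm(a)} If $E-E_0$ and $P$ are bounded, then $|J-I|\le CL$.

{\rm(b)} If $|J-I|\le CL$, then $E-E_0=\cE(J)+O(L^{-1/2})$.
\end{lemma}

\Proof Let $\zeta=y^{-1}$, regard $J$ as a subset of $\mathbb I$, and let
$\mathcal W=\{n\in\mathbb I:|\zeta(n)|<q\}$. As in the zero-temperature Yang--Yang
argument, the equation for $\ve$ gives
\[
 E-h_0N=\sum_b\ve(\la_b)-\int_{-q}^q\ve\,y'+\frac L{2\pi}\int_{-q}^q\ve .
\]
The function $u\mapsto\min(\ve(\zeta(u)),0)$ is continuous, and its derivative has total
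variation $O(1/L)$. By the Euler--Maclaurin formula,
$\int_{-q}^q\ve y'=\sum_{n\in\mathcal W}\ve(\zeta(n))+O(1/L)$. For the ground state,
$\mathcal W=I$ by \eqref{ground}. Therefore, for every state,
\begin{equation}\label{X}
 E-E_0=\sum_{n\in J\triangle\mathcal W}|\ve(\zeta(n))|+O(1/L).
\end{equation}

(a) Write $y(\pm q)=n_0\pm\ell_0$. Convexity of $\mathsf e$ and $y'\le CL$ imply
$\big||n-n_0|-\ell_0\big|\le CL|\ve(\zeta(n))|$. The set $\mathcal W$ minimises
$\sum(|n-n_0|-\ell_0)$ among finite subsets of $\mathbb I$. Hence \eqref{X} gives
\[
 \sum_{n\in J}|n-n_0|-\sum_{n\in J'}|n-n_0|\le CL
\]
for every set $J'$ of $N$ sites. Take for $J'$ the block of consecutive sites adjacent to
$n_0$ that has as many sites as $J$ in each of $\{n<n_0\}$ and $\{n\ge n_0\}$. The left
side is then $|J-J'|$. We have $J'=I+s$ for an integer $s$, and $\sum J_b=sN+O(L)$. As
$P$ is bounded, so is $s$. This proves (a).

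(b) By Lemma~\ref{stab}, $y=Lp/2\pi+O(1)$, so $\zeta(n)=p^{-1}(2\pi n/L)+O(1/L)$. Thus
$\mathcal W$ and $I$ differ by $O(1)$ sites, each contributing $O(1/L)$ to \eqref{X}.
Also
\[
 \sum_{n\in J\triangle I}\big||n|-N/2\big|=\sum_b(|J_b|-|I_b|)\le CL .
\]
So $J\triangle I$ has $O(\sqrt L)$ elements, all of size $O(L)$. Substituting into
\eqref{X} gives (b). \qed

\subsection{Parametrisation by two Young diagrams}

Let $Y^\pm$ be Young diagrams with rows $Y_i^\pm$ and $m_\pm$ boxes. Assume that
$M=m_++m_-$ is at most a small multiple of $N$, depending on $k$. We build a state
$J(Y^+,Y^-)$ of momentum $k_N$ from the ground state as follows.
\begin{enumerate}
\item Increase the $j=Lk_N/2\pi-m_++m_-$ largest quantum numbers by one. This creates
the deep hole.
\item For each $i$, increase the $i$-th largest quantum number by $Y_i^+$, and decrease
the $i$-th smallest by $Y_i^-$.
\end{enumerate}

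\begin{prop}\label{classify}
Let $t>0$ be small and $N$ large. Every state of momentum $k_N$ has
$E-E_0\ge\omega_*(k)-o(1)$. If $E-E_0\le\omega_*(k)+t$, then the state is of the form
$J(Y^+,Y^-)$ with $M\le CtN$. The energy of $J(Y^+,Y^-)$ is given by
\begin{equation}\label{linear}
 E-E_0=\omega_*(k)+\frac{2k_F}N\big[(v_F-v(\vt))m_++(v_F+v(\vt))m_-\big]
 +O(M^2/N^2)+o(1),
\end{equation}
where $o(1)$ refers to $N\to\infty$.
\end{prop}

\Proof By Lemma~\ref{energy} we may replace $E-E_0$ by $\cE(J)$. The sequence $J_b-I_b$
is non-decreasing. Its positive terms are the rows of a Young diagram, and the moduli of
its negative terms are the rows of a second one. Let $x_1\ge x_2\ge\dots$ and
$x_1'\ge x_2'\ge\dots$ be their column lengths, multiplied by $2\pi/L$. Then
\[
 x_1+x_1'\le2k_F,\qquad \sum x_i-\sum x_i'=k_N .
\]
Perform the displacements column by column. The contribution of the $i$-th column to
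$\cE$ telescopes to
\begin{equation}\label{column}
 \mathsf e\Big(k_F+\frac{(2i-1)\pi}L\Big)
 -\mathsf e\Big(k_F-x_i+\frac{(2i-1)\pi}L\Big)\ \ge\ \omega_*(x_i),
\end{equation}
the inequality coming from convexity. The same holds for $x_i'$.

Let $\|x\|$ be the distance from $x$ to $2k_F\Z$. We have $\omega_*(x)=\omega_*(\|x\|)$,
and the numbers $\|x_i\|,\|x_i'\|$ add up to at least $\|k_N\|$. Lemma~\ref{subadd} gives
$\cE\ge\omega_*(k_N)$. It also shows that, if $\cE\le\omega_*(k_N)+2t$, then all these
numbers but one add up to $O(t)$. The remaining one is $\|k_N\|+O(t)$. Every other
column is thus $O(t)$ or $2k_F-O(t)$.

If some $x_i$ were $2k_F-O(t)$, then all $x_l'$ would be $O(t)$, and so would their sum.
This would give $k_N\ge2k_F-O(t)$, which is false. If some $x_i'$ were $2k_F-O(t)$, the
same argument would give $k_N<0$. So all columns but one have total length $O(t)$. Since
$k>0$, the long column is $x_1$. Deleting it from the first diagram gives $Y^+$, and the
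second diagram is $Y^-$.

For \eqref{linear}, expand the left side of \eqref{column}. The long column gives
$\omega_*(x_1)+O(1/L)$, with $x_1=k_N-2\pi(m_+-m_-)/L$ and $\omega_*'(k)=v(\vt)$. Any
other column of length $x$ gives $x\,(v_F+O(M/N))$. \qed

\section{Asymptotic behaviour of the form factors}\label{ff}

In this section $k\notin\mathcal X$ and $J=J(Y^+,Y^-)$. We assume that
\[
 \delta=|k_N-k|+(M+\log N)/N
\]
is small. The symbol $o(1)$ stands for a quantity that tends to zero with $\delta$,
uniformly in the diagrams.

\subsection{The shift function}

\begin{lemma}\label{shift}
All roots lie within $O(\delta)$ of $[-q,q]$, and
$\eta(f)=\eta_\vt(f)+O(\delta\|f\|_{C^2})$. Consequently $F=-\nu+O(\delta)$, with any
fixed number of derivatives, on $|\Im z|\le c/2$. Also $R\to R_\vt$ as $\delta\to0$,
locally uniformly off $[-q,q]$.
\end{lemma}

\Proof We have $|J-J(\emptyset,\emptyset)|\le2M$, so by Lemma~\ref{stab} it suffices to
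treat empty diagrams. The same lemma shows that $F$ and its derivatives are bounded.
With $z_b=y_0^{-1}(J_b)$, Taylor's formula gives
\[
 f(\la_b)=f(z_b)-f'(z_b)F(z_b)/y_0'(z_b)+O(\|f\|_{C^2}L^{-2}).
\]
The set $\{z_b\}$ is $\{\mu_a\}$ with a point $\vt+O(\delta)$ removed and a point
$q+O(1/L)$ added. Summation over $b$ yields
\[
 \eta(f)=f(q)-f(\vt)-\int_{-q}^qf'F+O(\delta\|f\|_{C^2}).
\]
For $f=\theta(z-\cdot)/2\pi$ this is equation \eqref{nu} for $-F$, up to $O(\delta)$.
Hence $F=-\nu+O(\delta)$ on $[-q,q]$, which gives the estimate of $\eta$. The other
claims follow by applying it to the $z$-derivatives of $\theta(z-\cdot)$ and to
$\log(z-\cdot)$. \qed

\medskip
We put $\nu_a=-F(\mu_a)$ and introduce the state-dependent exponents
\[
 \hat\nu_+=1+\nu_N=\nu_++O(\delta),\qquad\hat\nu_-=\nu_1=\nu_-+O(\delta).
\]
By Lemma~\ref{stab}, for two pairs of diagrams with the same $m_+$ and $m_-$,
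\begin{equation}\label{lip}
 |\hat\nu_\pm(Y^+,Y^-)-\hat\nu_\pm(\tilde Y^+,\tilde Y^-)|
 \le\frac CN\big(|Y^+\triangle\tilde Y^+|+|Y^-\triangle\tilde Y^-|\big).
\end{equation}

The solutions of $y(z)\in\mathbb I$ in $[-q,q]$ that are not Bethe roots lie within
$O(\delta)$ of $-q$, $\vt$ or $q$. There $F$ is not an integer, because
$k\notin\mathcal X$. Since $\mu_a$ is not a Bethe root of $J$, it follows from \eqref{da}
that $d_a\ne0$.

\subsection{Extraction of the sine determinant}

Let $u_a=y(\mu_a)=I_a-\nu_a$.

\begin{lemma}\label{factor}
One has $w(J)=W\,U\,\cD_N^2$, where
\begin{gather*}
 W=\det{}^2\Big[\frac{\sin\pi(u_a-J_b)}{\pi(u_a-J_b)}\Big]
 =\mathsf C(u,J)\prod_a\frac{\sin^2\pi\nu_a}{\pi^2},\\
 U=\frac{e^{-\eta\otimes\eta(Q_N)}}{g(\mu)\,g(\la)}\prod_a\frac{y'(\mu_a)}{y_0'(\mu_a)},
 \qquad Q_N(z,w)=\log\Big[|z-w+ic|\,\frac{2\pi(y(z)-y(w))}{L(z-w)}\Big].
\end{gather*}
Here $g(\la)=\det[\delta_{ab}-K(\la_a-\la_b)/2\pi y'(\la_b)]$, and $g(\mu)$ is defined in
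the same way with $y_0$.
\end{lemma}

\Proof By \eqref{da}, $d_a^2=4|R(\mu_a+ic)|^2\sin^2\pi\nu_a$. The product of the factors
$|R(\mu_a+ic)|^2$ with the product over $a<b$ in \eqref{slavnov} is
$\exp\{-\eta\otimes\eta(\log|z-w+ic|)\}$. Cauchy's determinant formula gives
\[
 \mathsf C(\mu,\la)=\mathsf C(u,J)\prod_ay'(\mu_a)y'(\la_a)\,
 \exp\Big\{-\eta\otimes\eta\Big(\log\frac{y(z)-y(w)}{z-w}\Big)\Big\}.
\]
The constant $2\pi/L$ may be inserted in the logarithm because $\eta(1)=0$. Finally,
$\det\mathcal G(\la)=g(\la)\prod_b2\pi y'(\la_b)$, and likewise for $\mu$. \qed

\medskip
This decomposition resembles the one recalled in the introduction. If the $u_a$ were independent
of $J$, the Cauchy--Binet formula would sum $W$ to the determinant of a discrete
generalised sine kernel. The interaction enters through the regular symmetric function
$U\cD_N^2$, and through the dependence of the $u_a$ on $J$.

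\subsection{The smooth part}

\begin{prop}\label{smooth}
One has
\[
 U=\frac{e^{\nu(-q)-\nu(q)-\eta_\vt\otimes\eta_\vt(Q)}}{\det^2(1-\cK)}+o(1),
 \qquad\cD_N=\cD(\vt)+o(1).
\]
\end{prop}

\Proof Suppose that a family of functionals converges uniformly on the holomorphic
functions bounded by $1$ in a fixed thin neighbourhood of $[-q,q]$. Then the Fredholm
determinants of $K$, or of $K-1$, relative to these functionals converge. Indeed the
series converge term by term and are dominated by Hadamard's inequality.

By Lemmas~\ref{stab} and \ref{shift}, the measure $\sum_b\delta_{\la_b}/y'(\la_b)$ tends
in this sense to Lebesgue measure on $[-q,q]$. So $g(\la)$, and similarly $g(\mu)$, tends
to $\det(1-\cK)$. Next, $Q_N\to Q$ with all derivatives, and Lemma~\ref{shift} applies in
each variable. Also
\[
 \log\prod_a\frac{y'(\mu_a)}{y_0'(\mu_a)}=\int_{-q}^qF'+O(1/L).
\]
This settles $U$.

For $\cD_N$ we must show that $\sigma_N(f)=\sum_af(\mu_a)r_a/d_a$ tends to
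$\sigma_\vt(f)$. Put $\Lambda_N(z)=R(z)/iR(z+ic)$. By \eqref{da} and
$y_0(\mu_a)\in\mathbb I$,
\begin{equation}\label{twoforms}
 \frac{r_a}{d_a}=\Res_{\mu_a}\frac{\Lambda_N}{1-e^{2\pi iF}}
 =\Res_{\mu_a}\frac{\Lambda_N}{1-e^{2\pi i(y-I_1)}} .
\end{equation}
The first denominator may vanish inside $(-q,q)$, so we use both forms.

Take closed squares of small half-side $\varrho$, centred at $-q$, $\vt$ and $q$, on
which $1-e^{-2\pi i\nu}\ne0$. Join them by two rectangles of the same height. Move the
four common vertical sides by $O(1/L)$, so that they are at distance at least $1/CL$ from
all $\mu_a$ and $\la_b$. In the squares use the first form in \eqref{twoforms}; its only
poles there are the $\mu_a$.

In the rectangles use the second form. As $\Im y$ has the sign of $\Im z$ and
$|\Im y|\ge L|\Im z|/2\pi$, its denominator has only real zeros. They are simple, and they
are Bethe roots, so they are cancelled by zeros of $R$. On the boundary of the rectangles
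this denominator is bounded away from zero. It tends to $1$ in the upper half-plane and
to $\infty$ in the lower one.

Thus $\sigma_N(f)$ is a sum of five contour integrals. Their integrands are uniformly
bounded by Lemma~\ref{Rbound}, and they converge off the real axis by Lemma~\ref{shift}.
By dominated convergence, uniformly in $f$, the limit of $2\pi i\sigma_N(f)$ is the sum of
\begin{itemize}
\item the integrals of $\Lambda f/(1-e^{-2\pi i\nu})$ around the three squares;
\item the integrals of $-\Lambda f$ from left to right above the two remaining segments.
\end{itemize}
Now use $\Lambda_-=e^{-2\pi i\nu}\Lambda_+$. The square at $q$ collapses onto the cut,
since $\Lambda$ is bounded there. In the square at $\vt$, push the lower half of the
contour onto the upper half; this crosses the pole of $\Lambda_+$. The result is
\eqref{sigma}. \qed

\subsection{The discrete part}

For a box of a Young diagram, $\xi(\square)$ denotes its content (column minus row) and
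$h(\square)$ its hook length. Put
\[
 \sz_\alpha(Y)=\prod_{\square\in Y}\frac{(\alpha+\xi(\square))^2}{h(\square)^2},\qquad
 \mathcal H=\frac1N\sum_\pm\sum_{\square\in Y^\pm}\log\frac{eN}{1+|\xi(\square)|}.
\]

\begin{prop}\label{discrete}
One has
\[
 W=\mathcal B\,N^{-1-\hat\nu_+^2-\hat\nu_-^2}\,
 \sz_{\hat\nu_+}(Y^+)\,\sz_{-\hat\nu_-}(Y^-)\,e^{O(\delta+\mathcal H)},
\]
where
\[
 \mathcal B=\Big(\frac{2\pi}e\Big)^{\nu(-q)-\nu(q)}
 \Big[\frac{2k_F\sin\pi\nu(\vt)}{\pi k}\,G(1+\nu_+)G(1-\nu_-)\Big]^2e^{\mathcal C}.
\]
\end{prop}

\Proof Translate all sites so that $I_a=a$ and $u_a=a-\nu_a$. The function
$F\circ y_0^{-1}$ has first and second derivatives $O(N^{-1})$ and $O(N^{-2})$. By
Lemma~\ref{shift},
\begin{equation}\label{profile}
 \nu_a=\varphi(a/N)+O(\delta),\qquad N(\nu_{a+1}-\nu_a)=\varphi'(a/N)+O(\delta).
\end{equation}
The hole is at the site $n_*=N+1-j=N(s_*+O(\delta))$. Let $W_0$ be the value of $W$ when
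$J$ is replaced by $J^0=\{1,\dots,N+1\}\setminus\{n_*\}$, \emph{the numbers $u_a$ being
kept unchanged}.

\medskip
{\it Step 1: the value of $W_0$.} Write $\Delta$ for the Vandermonde product, so that
$\Delta(1,\dots,N)=\prod_{a\le N}\Gamma(a)$. The reflection formula gives
\[
 \prod_{n=1}^{N+1}|u_a-n|=\pi^{-1}\big|\sin(\pi\nu_a)\,\Gamma(a-\nu_a)\,
 \Gamma(N+2-a+\nu_a)\big| .
\]
Hence $W_0=\mathfrak b^2\mathfrak h^2$, with
\[
 \mathfrak b=\frac{N!\,\Delta(1,\dots,N)\,\Delta(u)}
 {\prod_a|\Gamma(a-\nu_a)\Gamma(N+2-a+\nu_a)|},\qquad
 \mathfrak h=\frac{|\nu_{n_*}|}{N+1-n_*}\prod_{a\ne n_*}\Big|1+\frac{\nu_a}{n_*-a}\Big| .
\]
In $\mathfrak h$, extract $\exp\sum\nu_a/(n_*-a)$. In the convergent product that
remains, replacing $\nu_a$ by $\nu_{n_*}$ costs a factor $e^{O(\log N/N)}$. Euler's
product for the sine then gives
\[
 \mathfrak h=\frac{2k_F|\sin\pi\nu(\vt)|}{\pi kN}
 \exp\Big\{\mathrm{p.v.}\!\int_0^1\frac{\varphi(s)\,ds}{s_*-s}+O(\delta)\Big\}.
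\]
For $\mathfrak b$, let $\psi=\Gamma'/\Gamma$ and
$\gamma_a(x)=\log|\Gamma(a+x)|-\log\Gamma(a)-x\psi(a)$. Taylor's formula gives
\[
 \log\frac{\Delta(u)}{\Delta(1,\dots,N)}
 =-\sum_a\nu_a\big[\psi(a)-\psi(N+1-a)\big]
 -\frac12\sum_{a<b}\Big(\frac{\nu_b-\nu_a}{b-a}\Big)^2+O(1/N).
\]
The terms linear in $\nu_a$ cancel against those from the Gamma functions. Since
$\sum_{a\le N}\psi(a)=N\psi(N+1)-N$, Stirling's formula leaves
\[
 2\log\mathfrak b=\log\frac{2\pi N}e-\sum_{a<b}\Big(\frac{\nu_b-\nu_a}{b-a}\Big)^2
 -2\sum_a\gamma_a(-\nu_a)-2\sum_a\gamma_a(1+\nu_{N+1-a})+O(1/N).
\]
By \eqref{profile}, the double sum is the double integral in $\mathcal C$, with its
factor $\frac12$, up to $O(\delta)$.

Let $x_a$ be either $-\nu_a$ or $1+\nu_{N+1-a}$, and $x(s)$ its limiting profile. The
number $x_1$ stays away from the integers, and $|x_a-x_1|\le Ca/N$. For large $a$ we have
$\gamma_a'(x)=x/a+O(a^{-2})$. Hence, by \eqref{profile},
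\[
 2\sum_a\big[\gamma_a(x_a)-\gamma_a(x_1)\big]
 =\int_0^1\frac{x(s)^2-x(0)^2}s\,ds+O(\delta).
\]
The identity $G(z+1)=\Gamma(z)G(z)$ and the asymptotic expansion of $G$ give
\[
 2\sum_{a\le N}\gamma_a(x_1)=x_1^2\log N+x_1\log\frac{2\pi}e-2\log|G(1+x_1)|+O(1/N).
\]
We keep the exact value $x_1=-\hat\nu_-$ or $\hat\nu_+$ in the coefficient of $\log N$,
and replace it by its limit elsewhere. Altogether,
$W_0=\mathcal B\,N^{-1-\hat\nu_+^2-\hat\nu_-^2}e^{O(\delta)}$.

\medskip
{\it Step 2: the ratio $W/W_0$.} Each box moves one quantum number by one step. The box
of $Y^+$ with content $\xi$ moves it from $N+1+\xi$ to $N+2+\xi$. The box of $Y^-$ with
content $\xi$ moves it from $1-\xi$ to $-\xi$.

First consider the Vandermonde product. All moves take place at distance of order $N$
from $n_*$. So adjoining the site $n_*$ to both $J$ and $J^0$ changes the ratio
$\Delta(J)/\Delta(J^0)$ by $e^{O(\delta)}$. The new ratio is the product of the ratios
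for $Y^+$ alone and for $Y^-$ alone, times
\[
 \prod_{i,l}\Big(1-\frac{Y_i^+Y_l^-}{(N+2-i-l+Y_i^+)(N+2-i-l+Y_l^-)}\Big)
 =e^{O(\delta^2)} .
\]
By the Weyl dimension and hook content formulae \cite[\S I.3]{Mac},
\begin{equation}\label{weyl}
 \frac{\Delta(J)}{\Delta(J^0)}
 =e^{O(\delta)}\prod_\pm\prod_{\square\in Y^\pm}\frac{N+1+\xi(\square)}{h(\square)} .
\end{equation}

Now consider $\prod|u_a-J_b|^{-1}$, and put $\tilde\nu_i=\nu_{N+1-i}$. A box of $Y^+$
with content $\xi$ multiplies this product by the modulus of
\begin{equation}\label{box}
 \prod_{i=1}^N\frac{\xi+i+\tilde\nu_i}{\xi+i+1+\tilde\nu_i}
 =\frac{\xi+\hat\nu_+}{\xi+N+1+\tilde\nu_N}
 \prod_{i=1}^{N-1}\Big(1+\frac{\kappa_i}{N(\xi+i+1+\tilde\nu_i)}\Big).
\end{equation}
Here $\kappa_i=N(\tilde\nu_{i+1}-\tilde\nu_i)$ is bounded, and
$\kappa_{i+1}-\kappa_i=O(1/N)$.

If $\xi+i$ is bounded, then $i\le M+C$, so $\tilde\nu_i=\nu(q)+O(\delta)$ stays away from
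the integers. Thus $|\xi+i+1+\tilde\nu_i|\ge(1+|\xi+i|)/C$ for all $i$. The logarithm of
the last product in \eqref{box} is therefore
\[
 \frac1N\sum_{i\ne-\xi}\frac{\kappa_i}{\xi+i}+O(1/N).
\]
When $\xi<0$, pair the indices $i=|\xi|\pm l$ for $0<l<|\xi|$. Each pair contributes
$O(1/N)$ to the sum. For either sign of $\xi$, the unpaired indices contribute
$O(\log(eN/(1+|\xi|)))$.

Combining this with \eqref{weyl}, the box contributes to $\sqrt{W/W_0}$ the factor
\[
 \frac{|\xi+\hat\nu_+|}{h(\square)}
 \exp O\Big(\frac1N\log\frac{eN}{1+|\xi|}\Big).
\]
A box of $Y^-$ produces $\prod_a(\xi+a-1-\nu_a)/(\xi+a-\nu_a)$ in place of \eqref{box}.
The same argument gives the same factor with $-\hat\nu_-$ in place of $\hat\nu_+$. \qed

\medskip
Lemma~\ref{factor} and Propositions~\ref{smooth} and \ref{discrete} together give
\begin{equation}\label{uniform}
 w(J)=\big(\cA(k)+o(1)\big)\,N^{-1-\hat\nu_+^2-\hat\nu_-^2}\,
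 \sz_{\hat\nu_+}(Y^+)\,\sz_{-\hat\nu_-}(Y^-)\,e^{O(\mathcal H)} .
\end{equation}

\section{Leading behaviour of the structure factor}\label{sum}

\subsection{Proof of Theorem~\ref{main}}

The vanishing below the threshold is contained in Proposition~\ref{classify}. By the
same proposition, the states that contribute to $S_N(k_N,\omega_*(k)+t)$ have
$\delta\le Ct$ for large $N$. From now on $o(1)$ refers to $N\to\infty$ followed by
$t\to0$.

Fix $m_+$ and $m_-$, and use the notations of Appendix~\ref{zmeas}. A chain of length
$\ell$ contributes at most $\ell\log(e^2N/\ell)$ to $N\mathcal H$. Hence
\[
 \mathcal H\le Ct\sum_\pm\Big(\log\frac{eN}{1+m_\pm}+\Ent(Y^\pm)\Big).
\]
We write $\sz_\alpha(Y)=\bP^\alpha(Y)\,(\alpha^2)_m/m!$. For $x$ in a compact subset of
$(0,\infty)$, the $x$-derivative of $\log[N^{-x}(x)_m]$ is $O(\log(eN/(1+m)))$. Therefore
\[
 N^{-\hat\nu_\pm^2}(\hat\nu_\pm^2)_{m_\pm}
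 =N^{-\nu_\pm^2}(\nu_\pm^2)_{m_\pm}\Big(\frac{eN}{1+m_\pm}\Big)^{O(t)} .
\]

By \eqref{lip}, for small $t$ the exponents $\hat\nu_\pm$ are $1$-Lipschitz functions of
$(\mathbf x(Y^+),\mathbf x(Y^-))$. They lie within $Ct$ of $\nu_\pm$. Extend them to
$\ell^1\times\ell^1$ by McShane's formula and truncate, so that both properties are kept.
Theorem~\ref{freeze} then shows that, for $|b|\le Ct$,
\[
 \sum_{|Y^\pm|=m_\pm}\bP^{\hat\nu_+}(Y^+)\,\bP^{-\hat\nu_-}(Y^-)\,
 e^{b(\Ent(Y^+)+\Ent(Y^-))}=1+o(1),
\]
uniformly in $m_\pm$. Applying this with both signs of $b$ to \eqref{uniform}, we obtain
\[
 L\sum_{|Y^\pm|=m_\pm}w(J)=\frac{\cA(k)+o(1)}D\prod_\pm
 N^{-\nu_\pm^2}\frac{(\nu_\pm^2)_{m_\pm}}{m_\pm!}
 \Big(\frac{eN}{1+m_\pm}\Big)^{O(t)} .
\]

It remains to sum over $m_\pm$. Put $a_\pm=2k_F(v_F\mp v(\vt))$, which is positive by
Lemma~\ref{convex}. By \eqref{linear}, the set of contributing states lies between the
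two sets defined by $a_+m_++a_-m_-\le(1\pm Ct)tN$. Now let $N\to\infty$ at fixed $t$, with
$Ct<\nu_-^2$. Since $(x)_m/m!\sim m^{x-1}/\Gamma(x)$, the sums converge to integrals in
the variables $m_\pm/N$. After rescaling these variables by $t$, the upper and lower
limits of $t^{-\beta}S_N$ are both of the form
\[
 \frac{\cA(k)+o(1)}D\;t^{O(t)}
 \int_{\substack{x_\pm>0\\a_+x_++a_-x_-\le1+O(t)}}
 \prod_\pm\frac{x_\pm^{\nu_\pm^2-1+O(t)}}{\Gamma(\nu_\pm^2)}\,dx_\pm .
\]
As $t\to0$ we have $t^{O(t)}\to1$, and the integral tends to the Dirichlet integral
$\Gamma(1+\beta)^{-1}a_+^{-\nu_+^2}a_-^{-\nu_-^2}$. This proves \eqref{asymp}. \qed

\subsection{Proof of Proposition~\ref{nonzero}}

For $k\notin\mathcal X$, all factors in \eqref{ampl} other than $\cD(\vt)$ are non-zero.
Formula \eqref{sigma} makes sense for complex $\vt$ near $(-q,q)$, with the path of the
second integral passing above $\vt$, provided that $\nu(-q)$ and $\nu(\vt)$ are not
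integers. Its value is independent of the small radius $\varrho$, which can be taken
locally constant in $\vt$. So $\cD$ is holomorphic in a complex neighbourhood of
$(-q,q)$ with a discrete set removed. This set is connected, and it suffices to show that
$\cD$ has a non-zero limit as $\vt\uparrow q$.

Let $\chi=(1-\cK)^{-1}K(\cdot-q)/2\pi$. This function is positive on $[-q,q]$, and
$1+\int_{-q}^q\chi=Z(q)$ by the symmetry of $\cK$. As $\vt\uparrow q$,
\[
 \frac{\nu}{q-\vt}\to\chi,\qquad\frac k{q-\vt}\to Z(q),\qquad
 \frac{R_\vt(z)-1}{q-\vt}\to-\frac1{z-q}-\int_{-q}^q\frac{\chi(w)\,dw}{z-w}.
\]
In particular $1-e^{-2\pi i\nu}$ has no zero in a fixed neighbourhood of $[-q,q]$. We may
then write \eqref{sigma} as a single integral over a fixed loop around the interval,
\[
 \sigma_\vt(f)=\frac1{2\pi i}\oint
 \frac{(R_\vt(z)-1)f(z)\,dz}{iR_\vt(z+ic)(1-e^{-2\pi i\nu(z)})}
 \ \longrightarrow\ \sigma(f):=\frac{f(q)}{2\pi\chi(q)}+\frac1{2\pi}\int_{-q}^qf .
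\]
The limit of $\cD$ is the determinant of the operator
\[
 f\mapsto(1-\cK)f-\frac{K(\cdot-q)f(q)}{2\pi\chi(q)}+\sigma(f),
\]
a rank two perturbation of $1-\cK$. Since $\sigma(\chi)=Z(q)/2\pi$, it equals
\[
 \det(1-\cK)\,\det\begin{pmatrix}0&Z(q)\\-\sigma(\chi)/\chi(q)&1+\sigma(Z)\end{pmatrix}
 =\det(1-\cK)\,\frac{Z(q)^2}{2\pi\chi(q)}\ne0 .
\]
Finally, $\mathcal C$ and $\eta_\vt$ tend to zero and
$\sin(\pi\nu(\vt))/\pi k\to\chi(q)/Z(q)$. Hence $\cA\to D^2Z(q)^2$. \qed

\section*{Conclusion}

We have proved the threshold law \eqref{prediction} for the Bose gas at arbitrary
repulsion, in integrated form and with the thermodynamic limit taken first. Two features
of the lower edge made this possible: the states near it can be listed completely, and
their weights are non-negative.

Some questions remain open. We have not shown that \eqref{asymp} can be differentiated
in $t$. We have not treated the finite set $\mathcal X$, nor excluded isolated zeros of
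the amplitude. The singularity along Lieb's particle branch lies inside the continuum,
and its analysis would require control of states with several macroscopic excitations.
For the XXZ chain, Theorem~\ref{freeze} is available unchanged, but we do not have an
analogue of Proposition~\ref{classify}.

\appendix

\section{Some properties of the $z$-measures}\label{zmeas}

Let $Y$ have $m$ boxes, of which $n(Y)$ lie on the diagonal. Let $a_i,b_i$ be its
Frobenius coordinates. We cut $Y$ into \emph{chains}: the $i$-th arm together with its
diagonal box, of length $a_i+1$, and the $i$-th leg, of length $b_i$. Let
\[
 \mathbf x(Y)=m^{-1}(a_1+1,b_1,a_2+1,b_2,\dots,0,0,\dots)\in\ell^1,\qquad
 \Ent(Y)=-\sum_i\mathbf x_i\log\mathbf x_i,
\]
with $\mathbf x(\emptyset)=0$. Then $0\le\Ent(Y)\le\log m$ for $m\ge1$. For two diagrams
of the same size, $|Y\triangle\tilde Y|=m\|\mathbf x(Y)-\mathbf x(\tilde Y)\|_1$.

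We use three classical facts \cite{Mac,KOV,BO}.

\medskip
$\bullet$ Normalisation. For $\alpha\in\mathbb C$,
\begin{equation}\label{cauchy}
 \sum_{|Y|=m}\prod_{\square\in Y}\frac{|\alpha+\xi(\square)|^2}{h(\square)^2}
 =\frac{(|\alpha|^2)_m}{m!}.
\end{equation}
So, for real $\alpha\notin\Z$, the numbers
$\bP^\alpha(Y)=\sz_\alpha(Y)\,m!/(\alpha^2)_m$ form a probability measure on diagrams
with $m$ boxes. This is the $z$-measure of Kerov, Olshanski and Vershik.

\medskip
$\bullet$ Coherence. For $m'\le m$, let $\mathsf p(Y,Y')$ be the probability that the
entries $1,\dots,m'$ of a uniformly random standard tableau of shape $Y$ fill $Y'$. This
kernel does not depend on $\alpha$, and
\begin{equation}\label{coherence}
 \sum_{|Y|=m}\bP^\alpha(Y)\,\mathsf p(Y,Y')=\bP^\alpha(Y').
\end{equation}

$\bullet$ The Frobenius formula. The number of standard tableaux of shape $Y$ is
\begin{equation}\label{frob}
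 \dim Y=\frac{m!}{\prod_ia_i!\,b_i!}\
 \frac{\prod_{i<l}(a_i-a_l)(b_i-b_l)}{\prod_{i,l}(a_i+b_l+1)} .
\end{equation}

We need two consequences, uniform for $\alpha$ in a compact subset of $\R\setminus\Z$.
Each content occurs at most $n(Y)$ times, so
\begin{equation}\label{score}
 |\partial_\alpha\log\bP^\alpha(Y)|\le C\min\{m,\ n(Y)\log(2+m)\}.
\end{equation}
Next, replace $\alpha$ by $\alpha(1+i\sqrt{e-1})$ in \eqref{cauchy}. This multiplies the
factor of each diagonal box by $e$ and does not decrease the other factors. Hence
\begin{equation}\label{tail}
 \sum_{|Y|=m}\bP^\alpha(Y)\,e^{n(Y)}\le\frac{(e\alpha^2)_m}{(\alpha^2)_m}\le(2+m)^C .
\end{equation}

\section{Three auxiliary lemmas}

\begin{lemma}\label{convex}
One has $v'\ge2/Z$ on $\R$. Consequently $\mathsf e''\ge2/(\sup Z)^2$.
\end{lemma}

\Proof Since $\ve(\pm q)=0$, we have $\ve'-\cK\ve'=2z$. Together with $Z-\cK Z=1$, this
gives
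\[
 v(z)=2z+\frac1{2\pi}\int_{-q}^qK(z-w)Z(w)\big(v(w)-v(z)\big)dw .
\]
Differentiating,
\[
 Z(z)v'(z)=2+\frac1{2\pi}\int_{-q}^qK'(z-w)Z(w)\big(v(w)-v(z)\big)dw .
\]
Now $K'(z-w)$ has the sign of $w-z$. So if $v'\ge0$ on an interval containing $[-q,q]$,
then in fact $v'\ge2/Z$ on that interval. Regard $q$ as a free parameter. The function
$v'$ depends continuously on $q$ and tends to $2$ as $q\to0$. By continuity in $q$, the
bound holds on $[-q,q]$ for every $q$. By continuity in $z$, it extends to $\R$. Finally,
$\mathsf e'\circ p=v$ and $p'=Z$. \qed

\begin{lemma}\label{subadd}
Let $0<\kappa_0\le\kappa\le k_F$ and $k_F\ge a_1\ge a_2\ge\dots\ge0$, with
$\sum a_i\ge\kappa$. Then
\[
 \sum_i\omega_*(a_i)\ge\omega_*(\kappa)+C^{-1}\sum_{i\ge2}a_i,
\]
where $C$ depends on $\kappa_0$.
\end{lemma}

\Proof On $[0,k_F]$ the function $\omega_*$ increases, $\omega_*(0)=0$, and
$\omega_*''\le-2c_0$ for some $c_0>0$. So $\omega_*(a)/a$ is bounded below by a positive
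constant, and its derivative is at most $-c_0$. The case $a_1\ge\kappa$ follows at once.
If $a_1<\kappa$, put $b=\sum_{i\ge2}a_i$. Then
\[
 \sum_i\omega_*(a_i)\ge(a_1+b)\frac{\omega_*(a_1)}{a_1}
 \ge\omega_*(\kappa)+(a_1+b-\kappa)\frac{\omega_*(\kappa)}\kappa+c_0\kappa(\kappa-a_1).
\]
The non-negative numbers $a_1+b-\kappa$ and $\kappa-a_1$ add up to $b$. \qed

\begin{lemma}\label{Rbound}
In the setting of Section~\ref{ff}, let $x_0\in(-q,q)$ be at distance at least
$\varrho/2$ from $-q,\vt,q$, and at distance at least $1/CL$ from every $\mu_a$. For
small $\delta$, the function $R$ is uniformly bounded on the line $\Re z=x_0$.
\end{lemma}

\Proof Write $R(z)=\prod_a(1+t_a)$ with $t_a=(\mu_a-\la_a)/(z-\mu_a)$. By
Lemma~\ref{stab}, $\sum|\la_a-\mu_a|\le C$. So the indices with $|\mu_a-x_0|>\varrho/4$
give a bounded factor.

For the other indices, $J_a-I_a$ has a constant value $\epsilon\in\{0,1\}$. Hence, for
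some bounded real number $\alpha$ independent of $a$,
\[
 \la_a-\mu_a=\frac{\epsilon-F(\mu_a)}{y'(\mu_a)}+O(L^{-2})
 =\frac\alpha L+O\Big(\frac{|\mu_a-x_0|}L\Big).
\]
We have $\log|1+t_a|\le\Re t_a+|t_a|^2/2$, and $\sum|t_a|^2\le C$ over these indices. It
remains to bound $L^{-1}\sum\Re(z-\mu_a)^{-1}$.

Pair the $l$-th roots on the two sides of $x_0$. Their distances to $x_0$ are of order
$l/L$ and differ by $O(1/L+l^2/L^2)$. The function $s\mapsto\Re(z-x_0-s)^{-1}$ is odd,
and its derivative is at most $s^{-2}$ in modulus. So the pair contributes
$O(l^{-2}+1/L)$. The unpaired roots are at distance of order one from $x_0$ and
contribute $O(1/L)$ each. The total is bounded. \qed

\section{The freezing theorem}

The theorem below says that the $z$-measures remain almost normalised when their
parameter is allowed to depend on the diagram. The idea behind the proof is that of the
law of large numbers of Vershik and Kerov \cite{VK}: the macroscopic shape of a diagram is
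already visible in the first entries of a random tableau.

\begin{theorem}\label{freeze}
Fix $\alpha_1,\alpha_2\in\R\setminus\Z$. Let $\Phi_1,\Phi_2$ be real $1$-Lipschitz
functions on $\ell^1\times\ell^1$ with $|\Phi_i-\alpha_i|\le\tau$, and let $|b|\le\tau$.
For $\mathbf Y=(Y_1,Y_2)$ write $\Phi_i(\mathbf Y)=\Phi_i(\mathbf x(Y_1),\mathbf x(Y_2))$.
Then
\[
 \sum_{|Y_1|=m_1,\ |Y_2|=m_2}\ \prod_{i=1,2}\bP^{\Phi_i(\mathbf Y)}(Y_i)\,e^{b\Ent(Y_i)}
 \longrightarrow1\qquad\text{as }\tau\to0,
\]
uniformly in $m_1,m_2\ge0$, in $\Phi_1,\Phi_2$ and in $b$.
\end{theorem}

\Proof We may assume that $\tau\le\tau_0<\frac12$, where the intervals
$[\alpha_i-\tau_0,\alpha_i+\tau_0]$ contain no integer. All constants below depend only
on $\alpha_1,\alpha_2,\tau_0$. Let $\Sigma(T)$ be the sum in the theorem with $m_i$
replaced by $\min(m_i,T)$. We compare $\Sigma(2T)$ with $\Sigma(T)$ for large $T$.

Let $\mathbf Y$ and $\mathbf Y'$ run over the pairs that occur in $\Sigma(2T)$ and
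$\Sigma(T)$ respectively. By \eqref{coherence}, applied at fixed $\mathbf Y'$,
\begin{align}
 \Sigma(2T)&=\sum_{\mathbf Y,\mathbf Y'}\prod_i\bP^{\Phi_i(\mathbf Y)}(Y_i)\,
 e^{b\Ent(Y_i)}\,\mathsf p(Y_i,Y_i'),\label{S2T}\\
 \Sigma(T)&=\sum_{\mathbf Y,\mathbf Y'}\prod_i\bP^{\Phi_i(\mathbf Y')}(Y_i)\,
 e^{b\Ent(Y_i')}\,\mathsf p(Y_i,Y_i').\label{ST}
\end{align}
Call $(\mathbf Y,\mathbf Y')$ \emph{good} if, for $i=1,2$,
\[
 n(Y_i)\le\log^2T,\qquad\|\mathbf x(Y_i)-\mathbf x(Y_i')\|_\infty\le T^{-1/3}.
\]

{\it Good terms.} The vectors $\mathbf x(Y_i)$ and $\mathbf x(Y_i')$ are supported on the
first $2\log^2T$ coordinates. So $\Phi_i(\mathbf Y)-\Phi_i(\mathbf Y')$ and
$\Ent(Y_i)-\Ent(Y_i')$ are $O(T^{-1/4})$. By \eqref{score}, corresponding good terms in
\eqref{S2T} and \eqref{ST} have ratio $1+O(T^{-1/5})$.

\medskip
{\it Bad terms, at fixed parameters.} Consider the probability measure
$\prod_i\bP^{\alpha_i'}(Y_i)\,\mathsf p(Y_i,Y_i')$, with $|\alpha_i'-\alpha_i|\le\tau_0$
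fixed. By \eqref{tail}, the probability that $n(Y_i)>\log^2T$ is smaller than any power
of $1/T$.

Now fix a diagram $Y$ with $n=n(Y)\le\log^2T$ and with $m\in(T,2T]$ boxes; if $m\le T$,
then $Y'=Y$ and there is nothing to prove. Encode a standard tableau by the word whose
$l$-th letter names the chain containing $l$. This encoding is injective. The number of
all words with the same letter counts is $m!/\prod(a_i+1)!\,b_i!$, which by \eqref{frob}
is at most $m^{n^2}\dim Y$.

In a uniformly random word, the frequency of a given letter among the first $T$ places
differs from its overall frequency by more than $T^{-1/3}$ with probability at most
$2e^{-2T^{1/3}}$. This is Hoeffding's inequality for sampling without replacement
\cite{Hoe}. For a uniformly random tableau, the second condition of goodness therefore
fails with probability at most
\[
 4n\,(2T)^{n^2}e^{-2T^{1/3}} .
\]
This is again smaller than any power of $1/T$.

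\medskip
{\it Bad terms, at variable parameters.} Take a grid of mesh $1/T$ in
$[\alpha_i-\tau_0,\alpha_i+\tau_0]$. By \eqref{score}, for every $\alpha$ in this interval
and $|Y|\le2T$,
\[
 \bP^\alpha(Y)\le C\sum_{\alpha'\in\text{grid}}\bP^{\alpha'}(Y).
\]
The grids have $O(T)$ points, and the entropy factors have product at most $2T$. So the
bad terms contribute $O(1/T)$ to each of \eqref{S2T} and \eqref{ST}.

\medskip
We have shown that
\[
 \Sigma(2T)=\big(1+O(T^{-1/5})\big)\Sigma(T)+O(1/T).
\]
Fix a large $T_0$. By \eqref{score} and \eqref{cauchy}, $\Sigma(T_0)=1+O(\tau T_0)$ when
$\tau T_0\le1$. Iterate along $T=2^lT_0$ until $T\ge\max(m_1,m_2)$. The errors are
summable, so the sum in the theorem equals
\[
 1+O(\tau T_0)+O(T_0^{-1/5}).
\]
Let $\tau\to0$ and then $T_0\to\infty$. \qed

\end{document}
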